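\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\I{\mathcal{I}}
\newcommand\J{\mathcal{J}}
\newcommand\F{\mathrm{F}}
\newcommand\IA{\mathrm{IA}}
\newcommand\Mod{\mathrm{Mod}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Out{\mathrm{Out}}

\title[Johnson filtrations]{Finite generation of all terms of the Johnson filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 20F65, 57K20; Secondary: 20F14, 20F28, 20J05}
\keywords{Torelli group, Johnson filtration, BNSR invariants, Tanaka's finiteness criterion}

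\begin{document}

\begin{abstract}
We prove that all terms of the lower central series and of the Johnson filtration of the Torelli group are finitely generated in every genus $g\geq3$, and that the same holds for the automorphisms of free groups of rank $n\geq3$. Both ranges are optimal. The main tool is a counterpart for groups of Tanaka's reduction to the first kind: a normal subgroup $N$ of a finitely generated group $G$, with $G/N$ nilpotent, is of type $\F_m$ if and only if $N[G,G]$ is.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $S_g^b$ be a compact oriented surface of genus $g$ with $b\in\{0,1\}$ boundary components. Its \emph{Torelli group} $\I_g^b$ consists of the mapping classes that act trivially on homology. It is the first term of the \emph{Johnson filtration}, whose $k$-th term $\J_g^b(k)$ is the kernel of the action (outer, if $b=0$) of the mapping class group on the largest $k$-step nilpotent quotient of $\pi_1(S_g^b)$. The second term is the \emph{Johnson kernel}. For the automorphisms of a free group of rank $n$, the same construction gives a group $\IA_n$ and a filtration $\IA_n(k)$. In both cases the $k$-th term of the filtration contains the $k$-th term of the lower central series of the first one.

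Magnus \cite{Mag} proved that $\IA_n$ is finitely generated, and Johnson \cite{J83} did the same for $\I_g^b$ when $g\geq3$. Whether the other terms are finitely generated is a long-standing problem (see \cite{Mar} and the introduction of \cite{CEP}). Dimca and Papadima \cite{DP} showed that the Johnson kernel has a finite first Betti number for $g\geq4$. Ershov and He \cite{EH} brought in the Bieri--Neumann--Strebel invariant, and obtained finite generation of the second terms for $g\geq12$ and $n\geq4$. Church, Ershov and Putman \cite{CEP} reached $g\geq4$ for the second term, and proved that the $k$-th terms, $k\geq3$, are finitely generated when $g\geq2k-1$ and $n\geq4k-3$. In genus three, Gaifullin \cite{Gai} showed that the abelianization of the Johnson kernel is finitely generated. These are the best results known to us. For each fixed $g$ or $n$ they cover finitely many terms, and for $g=3$ or $n=3$ only the first.

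Our starting point is the work of Marini, Medori and Nacinovich \cite{MMN} on Tanaka's finiteness theorem \cite{Tan70}. They decide a finiteness question over a graded nilpotent Lie algebra by a \emph{reduction to the first kind}, i.e.\ to the abelianization. The deeper layers are discarded one at a time. The reason is a lemma of Tanaka: by a trace computation, a central commutator $[X,Y]$ cannot shift the homogeneous summands of a module isomorphically, unless they vanish \cite[Lemma 2.7 and Theorem 2.8]{MMN}. We carry this idea over to discrete groups. No trace is available there. Its place is taken by the fact that the $n^2$-th power of a central commutator is a word of length $4n$.

Our main result, Theorem~\ref{thm-main}, shows that \emph{all terms of the Johnson filtrations and of the lower central series of $\I_g^b$ and $\IA_n$ are finitely generated, for all $g\geq3$ and $n\geq3$}. In particular, the Johnson kernel of genus three is finitely generated. The statement fails for $g=2$ and $n=2$.

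\smallskip
The paper is organized as follows.

In \S\ref{sec-char} we recall the invariants $\Sigma^m$ of Bieri, Neumann, Strebel and Renz, which govern the finiteness properties of normal subgroups with abelian quotient.

In \S\ref{sec-red} we prove the analogue of Tanaka's lemma. It yields Theorem~\ref{thm-red}, by which the same invariants govern all normal subgroups with \emph{nilpotent} quotient. An earlier criterion for their finite generation, due to Klinge \cite{Kl}, involves partial orders coming from all layers of the quotient; here only the first layer matters. Together with \cite{CEP,EH}, this already settles the cases $g\geq4$ and $n\geq4$.

The next three sections show that all nonzero characters of $\IA_n$ and $\I_g^1$ belong to $\Sigma^1$, by arguments that include $n=3$ and $g=3$. In \S\ref{sec-fix} the question is turned into a fixed point problem on ultrametric spaces. We solve it for $\IA_n$ in \S\ref{sec-IA}, and for the Torelli group in \S\ref{sec-Tor}, where the new ingredient is Lemma~\ref{lem-push}.

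In \S\ref{sec-high} we consider the higher invariants of the Torelli group.

The results are put together in \S\ref{sec-main}. There we also obtain that, for $g\geq3m+2$, either all terms of the Johnson filtration are of type $\F_m$, or none is. For $m\geq2$ we do not decide which alternative holds.

\subsubsection*{Notation}
\begin{itemize}
\item $[x,y]=xyx^{-1}y^{-1}$, \ $\gamma_1(G)=G$ and $\gamma_{k+1}(G)=[G,\gamma_k(G)]$.
\item A \emph{character} of a group is a homomorphism into $(\R,+)$.
\item A group is of \emph{type $\F_m$} if it has a classifying complex with finite $m$-skeleton. Thus $\F_1$ means finitely generated and $\F_2$ finitely presented.
\item $F_n$ is the free group on $x_1,\dots,x_n$.
\item $\Mod(S)$ is the mapping class group of $S$, relative to the boundary, and $T_c$ is the Dehn twist about a simple closed curve $c$.
\end{itemize}

\section{Characters and finiteness properties}\label{sec-char}
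Let $H$ be a group of type $\F_m$, with $m\geq1$, and $Y$ the universal cover of a classifying complex with finite $m$-skeleton. For a character $\chi\neq0$ of $H$, choose a \emph{height}, i.e.\ a continuous $\eta:Y\to\R$ with
\[
\eta(hy)=\chi(h)+\eta(y),\qquad\forall h\in H,\ \forall y\in Y.
\]
Let $Y_t$ be the largest subcomplex of $Y^{(m)}$ on which $\eta\geq t$. We write $\langle e\rangle$ for the smallest subcomplex containing a cell $e$. When $e$ ranges over the cells of a cocompact subcomplex, the oscillation of $\eta$ on $\langle e\rangle$ is bounded.

\begin{defn}
We say that $\chi\in\Sigma^m(H)$ if there is $D\geq0$ such that every map from a sphere of dimension ${<}\,m$ into $Y_0$ is null-homotopic in $Y_{-D}$.
\end{defn}

This is one of the standard equivalent forms of the definition. It is independent of the choices, so that $\Sigma^m(H)$ is invariant under $\Aut(H)$. For $m=1$ it says that, in a Cayley graph, any two vertices with $\chi\geq0$ can be joined through vertices with $\chi\geq-D$.

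\begin{thm}[\cite{BNS,BR,Renz}]\label{thm-BNSR}
Let $H$ be of type $\F_m$ and $[H,H]\subseteq N\subseteq H$. Then $N$ is of type $\F_m$ if and only if all nonzero characters of $H$ vanishing on $N$ belong to $\Sigma^m(H)$.\qed
\end{thm}

We need one implication of the $\Sigma$-criterion of the same authors, and recall its proof.

\begin{lem}\label{lem-crit}
If there is an $H$-equivariant cellular map $\phi:Y^{(m)}\to Y^{(m)}$ with $\eta\circ\phi\geq\eta+1$, then $\chi\in\Sigma^m(H)$.
\end{lem}
\begin{proof}
Since $Y^{(m)}$ is $(m-1)$-connected and the action is free, there is an equivariant homotopy $\Phi:Y^{(m-1)}\times[0,1]\to Y^{(m)}$ from the inclusion to $\phi$. By cocompactness it lowers $\eta$ at most by a constant $D_0$.

Let $\sigma$ be a map from a sphere of dimension ${<}\,m$ into $Y_0$. We can assume that its image lies in $Y^{(m-1)}$. It bounds a disc in $Y^{(m)}$, and for large $k$ the image of this disc by $\phi^k$ lies in $\{\eta\geq0\}$. The homotopies $\Phi(\phi^j\sigma,\cdot)$, for $0\leq j<k$, connect $\sigma$ to $\phi^k\sigma$ within $Y^{(m)}\cap\{\eta\geq-D_0\}$. This set is contained in some $Y_{-D}$.
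\end{proof}

\section{A finiteness criterion for nilpotent quotients}\label{sec-red}
\subsection{Invariant characters}
The following is our substitute for \cite[Lemma 2.7]{MMN}.

\begin{lem}\label{lem-comm}
Assume that
\begin{itemize}
\item $H$ is a normal subgroup of a group $G$, and $H$ is of type $\F_m$;
\item $\chi$ is a character of $H$, invariant under conjugation by $G$;
\item there are $x,y\in G$ with $[x,y]\in H$ and $\chi([x,y])\neq0$.
\end{itemize}
Then $\chi\in\Sigma^m(H)$.
\end{lem}
\begin{proof}
Exchanging $x$ and $y$ if necessary, we have $\chi([x,y])=-\epsilon<0$. By invariance, $\ker\chi$ is normal in $G$ and $H/\ker\chi$ is central in $G/\ker\chi$. Hence $z_n=[x^n,y^n]$ is congruent to $[x,y]^{n^2}$ modulo $\ker\chi$, so that
\begin{equation}\label{eq-quad}
z_n\in H,\qquad\chi(z_n)=-\epsilon n^2 .
\end{equation}

For each $g\in G$ there is a cellular map $f_g:Y^{(m)}\to Y^{(m)}$ with
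\[
f_g(hp)=(ghg^{-1})f_g(p),\qquad\forall h\in H,\ \forall p\in Y^{(m)}.
\]
Since $\chi(ghg^{-1})=\chi(h)$, the function $\eta\circ f_g-\eta$ is $H$-invariant, and hence bounded. Let $C$ be a common bound for $g=x^{\pm1},y^{\pm1}$. The composition
\[
f=(f_x)^n\circ(f_y)^n\circ(f_{x^{-1}})^n\circ(f_{y^{-1}})^n
\]
satisfies $f(hp)=(z_nhz_n^{-1})f(p)$ and $\eta\circ f\geq\eta-4Cn$. As $z_n\in H$, we can define $\phi(p)=z_n^{-1}f(p)$. This map is cellular and $H$-equivariant, and \eqref{eq-quad} gives
\[
\eta\circ\phi\geq\eta+\epsilon n^2-4Cn .
\]
For large $n$, Lemma~\ref{lem-crit} applies.
\end{proof}

\subsection{Reduction to abelian quotients}
\begin{thm}\label{thm-red}
Let $G$ be a finitely generated group and $N$ a normal subgroup with $G/N$ nilpotent. For every $m\geq1$ the following are equivalent:
\begin{itemize}
\item[$(i)$] $N$ is of type $\F_m$;
\item[$(ii)$] $N[G,G]$ is of type $\F_m$;
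\item[$(iii)$] $G$ is of type $\F_m$, and all nonzero characters of $G$ vanishing on $N$ belong to $\Sigma^m(G)$.
\end{itemize}
In this case all subgroups of $G$ containing $N$ are of type $\F_m$.
\end{thm}
\begin{proof}
Subgroups of finitely generated nilpotent groups are of type $\F_m$, and type $\F_m$ is preserved by extensions. This gives $(i)\Rightarrow(ii)$, the last assertion and, with Theorem~\ref{thm-BNSR}, also $(ii)\Leftrightarrow(iii)$.

Assume $(ii)$ and set $N_k=N\gamma_k(G)$. Then $N_2$ is of type $\F_m$, and $N_k=N$ for large $k$. Suppose that $N_k$ is of type $\F_m$ for some $k\geq2$, and let $\chi\neq0$ be a character of $N_k$ vanishing on $N_{k+1}$. Since $[G,N_k]\subseteq N_{k+1}$, it is $G$-invariant. The quotient $N_k/N_{k+1}$ is generated by the classes of the commutators $[x,y]$, with $x\in G$ and $y\in\gamma_{k-1}(G)$, so $\chi$ is nonzero on one of them. By Lemma~\ref{lem-comm}, $\chi\in\Sigma^m(N_k)$. Theorem~\ref{thm-BNSR} now shows that $N_{k+1}$ is of type $\F_m$, and $(i)$ follows by induction.
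\end{proof}

\begin{rmk}
For Lie algebras, the case $m=1$ follows from \cite{MMN}. Let $L$ be a graded Lie algebra in characteristic zero, with finitely many generators, all of degree one, and with $[L,L]$ finitely generated. Then $M=\gamma_kL/[\gamma_kL,\gamma_kL]$ is a finitely generated module over $\mathfrak m=L/\gamma_kL$, and $M/[\mathfrak m,\mathfrak m]M$ is finite dimensional. By \cite[Theorem 2.8]{MMN}, applied to the graded dual, $M$ is finite dimensional. This means that $\gamma_kL$ is finitely generated.
\end{rmk}

\begin{exam}
In Theorem~\ref{thm-red} it is not enough that $G/N$ be polycyclic. Take $G=F_2\rtimes\Z$, where the generator of $\Z$ acts on $H_1(F_2)$ by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and $N=[F_2,F_2]$. Then $N[G,G]=F_2$, while $N$ has infinite rank.
\end{exam}

\section{Fixed points and generic characters}\label{sec-fix}
Let $\chi$ be a character of a group $H$, and set $\|g\|=e^{-\chi(g)}$. We call $g$ \emph{live} if $\chi(g)\neq0$.

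\begin{defn}
A \emph{$\chi$-space} is a nonempty complete ultrametric space $(X,\rho)$ with an action of $H$ such that
\[
\rho(gx,gy)=\|g\|\,\rho(x,y),\qquad\forall g\in H,\ \forall x,y\in X.
\]
\end{defn}

By the contraction principle, a live $g$ has a unique fixed point $o(g)$ in $X$, and $o(hgh^{-1})=h\,o(g)$. In particular, \emph{all elements commuting with $g$ fix $o(g)$}. The ultrametric inequality gives
\begin{equation}\label{eq-disp}
\rho(gx,x)=\|g\|\,\rho(x,o(g))\qquad\text{if }\|g\|>1 .
\end{equation}
The next statement is a form of Brown's description of $\Sigma^1$ by actions on trees \cite{Br}.

\begin{prop}\label{prop-fix}
Let $H$ be finitely generated and $\chi\neq0$. If $H$ has a fixed point in every $\chi$-space, then $\chi\in\Sigma^1(H)$.
\end{prop}
\begin{proof}
For $g\neq h$ in $H$, let $\rho(g,h)$ be the infimum, over the edge paths from $g$ to $h$ in a Cayley graph, of the maximum of $\|\cdot\|$ on the vertices of the path. Set $\rho(g,g)=0$. This is an ultrametric, and left multiplication makes its completion a $\chi$-space. If $o$ is a fixed point, then $\rho(g,o)=\|g\|\rho(1,o)$. Hence $\rho(g,h)\leq\rho(1,o)$ whenever $\chi(g),\chi(h)\geq0$. Such vertices are therefore joined by a path on which $\chi\geq-\log(1+\rho(1,o))$.
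\end{proof}

We will move characters into general position by a device of \cite{CEP}.

\begin{lem}\label{lem-gen}
Let $H$ be a finitely generated normal subgroup of $\Gamma$. Assume that the image of $\Gamma$ in $\mathrm{GL}(H_1(H;\R))$ has an irreducible Zariski closure. Let $\chi$ be a character of $H$ and $B\subset H$ a finite set, each element of which has a live $\Gamma$-conjugate. Then there is $\gamma\in\Gamma$ such that all elements of $\gamma B\gamma^{-1}$ are live.
\end{lem}
\begin{proof}
For $h\in B$, the function $\gamma\mapsto\chi(\gamma h\gamma^{-1})$ comes from a nonzero regular function on the Zariski closure. By irreducibility the product of these functions is nonzero, so it does not vanish identically on the image of $\Gamma$.
\end{proof}

Since $\Sigma^m(H)$ is $\Gamma$-invariant, in proving that such a $\chi$ belongs to $\Sigma^m(H)$ we may assume that all elements of $B$ are live.

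\section{Characters of $\IA_n$}\label{sec-IA}
Let $n\geq3$. By \cite{Mag}, the group $\IA_n$ is generated by the automorphisms
\[
C_{ij}:x_i\mapsto x_jx_ix_j^{-1},\qquad M_{ijk}:x_i\mapsto x_i[x_j,x_k],
\]
where $i,j,k$ are distinct and the other generators are fixed. Let $\iota_j$ be the inner automorphism defined by $x_j$.

With $V=H_1(F_n;\R)$, there is an equivariant isomorphism of $H_1(\IA_n;\R)$ with $\mathrm{Hom}(V,\Lambda^2V)$ (see e.g.\ \cite{CEP,EH}). Up to sign, it sends $C_{ij}$ to $x_i^*\otimes(x_j\wedge x_i)$ and $M_{ijk}$ to $x_i^*\otimes(x_j\wedge x_k)$. As an $\mathrm{SL}_n$-module, this space is the sum of two nonisomorphic irreducible ones. The first is spanned by the classes of the $\iota_j$. The second is the kernel $W$ of the contraction, and contains the classes of the $M_{ijk}$. The class of $C_{ij}$ has nonzero components in both.

\begin{thm}\label{thm-IA}
For $n\geq3$, all nonzero characters of $\IA_n$ belong to $\Sigma^1(\IA_n)$.
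\end{thm}
\begin{proof}
Let $\chi\neq0$. We use Lemma~\ref{lem-gen}, with $\Gamma$ the preimage in $\Aut(F_n)$ of $\mathrm{SL}_n(\Z)$, which is Zariski dense in $\mathrm{SL}_n$. Thus we may assume that all $C_{ij}$ are live, and moreover that either all $\iota_j$ are live (if $\chi|_W=0$), or all $M_{ijk}$ are live (if $\chi|_W\neq0$). By Proposition~\ref{prop-fix}, it suffices to find a fixed point in a given $\chi$-space.

Suppose that all $\iota_j$ are live. An automorphism fixing $x_j$ commutes with $\iota_j$. Hence $o(\iota_j)=o(C_{ij})=o(\iota_k)$ for distinct $i,j,k$, and $o(\iota_j)$ is independent of $j$. Each Magnus generator fixes some $x_j$, and therefore this point.

Suppose that all $M_{ijk}$ are live. Fix $i$, and let $U$ be the commutator subgroup of $\langle x_j\mid j\neq i\rangle$. For $w\in U$, consider $R_w:x_i\mapsto x_iw$ and $L_w:x_i\mapsto wx_i$, which have the same class in $H_1(\IA_n;\R)$. Choose $u\in U$ with $R_u$ live, and set $p_i=o(L_u)$. All $R_w$ commute with $L_u$, and so they fix $p_i$. In particular the $M_{ijk}$ fix $p_i$. The live elements $R_u$ and
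\[
C_{ij}R_uC_{ij}^{-1}=R_{x_j^{-1}ux_j}
\]
both have $p_i$ as their fixed point, whence $C_{ij}p_i=p_i$. Finally, $C_{ik}$ and $C_{jk}$ are live and commute, so that $p_i=o(C_{ik})=o(C_{jk})=p_j$. This point is fixed by all Magnus generators.
\end{proof}

\section{Characters of the Torelli group}\label{sec-Tor}
In genus three we cannot rely on a large supply of commuting live elements. We use instead an inequality coming from separating twists.

\subsection{A fixed point lemma}
Let $\pi$ be a free group of rank $2h$ and fix $\zeta\in\pi$. We call a basis $(a_1,b_1,\dots,a_h,b_h)$ \emph{standard} if $[a_1,b_1]\cdots[a_h,b_h]$ is conjugate to $\zeta^{\pm1}$.

\begin{lem}\label{lem-push}
Let $\pi$ be normal in a group $H$, and $\chi$ a character of $H$. Assume that
\begin{itemize}
\item $h\geq2$, and there is a standard basis in which all $a_i$ are live;
\item for every standard basis and every $i$ there is $T\in\ker\chi$ which acts on $a_i,b_i$ as the conjugation by $[a_i,b_i]$, and commutes with the other elements of the basis.
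\end{itemize}
Then $\pi$ has a fixed point in every $\chi$-space of $H$.
\end{lem}
\begin{proof}
\emph{Step 1.} Take any standard basis and set $\delta=[a_i,b_i]$. Let $\alpha$ be a live element of $\langle a_i,b_i\rangle$, and $\beta$ a live element of the subgroup generated by the rest of the basis. We claim that
\begin{equation}\label{eq-ineq}
\rho(\delta\,o(\alpha),o(\alpha))\leq\rho(o(\alpha),o(\beta)).
\end{equation}
Indeed, $T$ commutes with $\beta$, and $\delta^{-1}T$ commutes with $\alpha$. Hence $T$ fixes $o(\beta)$ and maps $o(\alpha)$ to $\delta\,o(\alpha)$. As $T$ is an isometry, these two points are equidistant from $o(\beta)$, and \eqref{eq-ineq} is the ultrametric inequality.

\emph{Step 2.} Let $(a,b)$ and $(c,d)$ be consecutive pairs in a standard basis, with $\lambda=\|a\|>1$ and $\|c\|<1$. We show that $a,b,c$ have a common fixed point. Set
\[
x=o(a),\qquad y=o(c),\qquad r=\rho(bx,y).
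\]
We have $bx=o(bab^{-1})$ and $[a,b]\,bx=abx$. By \eqref{eq-disp}, and \eqref{eq-ineq} with $\alpha=bab^{-1}$ and $\beta=c$,
\begin{equation}\label{eq-first}
\lambda\,\rho(bx,x)=\rho(abx,bx)\leq r .
\end{equation}
It follows that $\rho(x,y)\leq r$.

Next we change the basis. With $b'=c^{-1}b$ and $s=dc^{-1}d^{-1}$, we have
\[
[da^{-1},ac^{-1}a^{-1}]\cdot[a,b']=(saca^{-1})\cdot(ac^{-1}ba^{-1}b^{-1}c)=s\,[a,b][c,d]\,s^{-1}.
\]
The elements $da^{-1},\,ac^{-1}a^{-1},\,a,\,b'$ form a basis of $\langle a,b,c,d\rangle$. Putting them in place of $a,b,c,d$, and conjugating the other elements by $s$, we obtain a new standard basis. We apply \eqref{eq-ineq} to it, with $\delta=[a,b']$, $\alpha=a$ and $\beta=ac^{-1}a^{-1}$. Since $o(\beta)=ay$, this gives
\[
\rho(\delta x,x)\leq\rho(x,ay)=\lambda\,\rho(x,y).
\]
On the other hand, $\delta$ is an isometry and $\delta^{-1}x=(b'ab'^{-1})x$. By \eqref{eq-disp},
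\[
\rho(\delta x,x)=\rho(x,\delta^{-1}x)=\lambda\,\rho(x,b'x).
\]
Hence $\rho(x,b'x)\leq\rho(x,y)\leq r$, and so $\rho(b'x,y)\leq r$. But
\[
\rho(b'x,y)=\rho(c^{-1}bx,c^{-1}y)=r/\|c\|,
\]
and $\|c\|<1$. Therefore $r=0$, and \eqref{eq-first} yields $x=bx=y$.

\emph{Step 3.} Take a standard basis in which $\chi$ is nonzero on each of the subgroups $A_i=\langle a_i,b_i\rangle$. The substitution $(a_i,b_i)\mapsto(a_ib_ia_i^{-1},a_i^{-1})$ preserves $A_i$ and $[a_i,b_i]$, and rotates the vector $(\chi(a_i),\chi(b_i))$ by a right angle. By repeating it we can give $\chi(a_i)$ either sign. Step 2 then shows that, for $i<h$, the group $A_i$ has a fixed point $p_i$, which is also fixed by a live element of $A_{i+1}$. The same argument, for the standard basis $(b_h,a_h,\dots,b_1,a_1)$, gives a fixed point $p_h$ of $A_h$. A live element has only one fixed point, so $p_1=\dots=p_h$.
\end{proof}

\subsection{Pushing handles}
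Let $g\geq3$. A \emph{BP map} will mean $T_cT_{c'}^{-1}$, where $c,c'$ are nonseparating curves forming the boundary of a two-holed torus in $S_g^b$. Up to inversion, all BP maps are conjugate in $\Mod(S_g^b)$. We use the following theorems of Johnson \cite{J79,J83,J85}:
\begin{itemize}
\item $\I_g^b$ is generated by finitely many BP maps;
\item with $V=H_1(S_g^b;\R)$, the space $H_1(\I_g^b;\R)$ is equivariantly isomorphic to $\Lambda^3V$ if $b=1$, and to $\Lambda^3V/V$ if $b=0$;
\item twists about separating curves vanish in $H_1(\I_g^b;\R)$.
\end{itemize}
The group $\Mod(S_g^b)$ acts on $V$ through $\mathrm{Sp}_{2g}(\Z)$, which is Zariski dense in $\mathrm{Sp}_{2g}$. Thus Lemma~\ref{lem-gen} applies to every $\chi\neq0$ and every finite set of BP maps.

Let now $S=S_g^1$. A \emph{handle} is a one-holed torus $Z$ in the interior of $S$. Collapsing $Z$ to a point $*$ gives a surface $S'$ of genus $h=g-1$ with one boundary component. By \cite[Proposition 3.19 and \S4.2]{FM} there is a central extension
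\[
1\longrightarrow\langle T_{\partial Z}\rangle\longrightarrow\Mod(\overline{S\setminus Z})\longrightarrow\Mod(S',*)\longrightarrow1,
\]
and point pushing identifies $\pi=\pi_1(S',*)$ with a normal subgroup of $\Mod(S',*)$, on which conjugation is the natural action. Let $P_Z\subset\Mod(S)$ be the image of the preimage of $\pi$.

The push along a simple nonseparating loop lifts to a BP map whose two-holed torus contains $Z$, and all such BP maps arise in this way. Since these loops generate $\pi$, we have $P_Z\subset\I_g^1$.

\begin{prop}\label{prop-handle}
For each handle $Z$ there is a finite set $B_Z\subset P_Z$ of BP maps with the following property. If $\chi$ is a character of $\I_g^1$ for which all elements of $B_Z$ are live, then $P_Z$ has a fixed point in every $\chi$-space.
\end{prop}
\begin{proof}
Let $\zeta\in\pi$ be a loop around $\partial S'$. Take the usual standard basis of simple nonseparating loops, and let $B_Z$ consist of the BP maps lifting $a_1,\dots,a_h$.

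Let $\widetilde H$ be the preimage of $\I_g^1$ in $\Mod(\overline{S\setminus Z})$, and $H=\widetilde H/\langle T_{\partial Z}\rangle$. As $\partial Z$ is separating, $\chi$ defines a character of $H$. In a $\chi$-space of $\I_g^1$, the fixed set of $T_{\partial Z}$ is closed and $\widetilde H$-invariant. It is nonempty, because $T_{\partial Z}$ commutes with the elements of $B_Z$. Hence it is a $\chi$-space of $H$.

It remains to check the second assumption of Lemma~\ref{lem-push}. For the usual basis, we take for $T$ the twist, in the appropriate direction, about a curve cutting off the $i$-th handle of $S'$. By the Dehn--Nielsen--Baer theorem \cite[Theorem 8.8]{FM} and point pushing, any other standard basis is the image of this one by a homeomorphism of $(S',*)$, possibly reversing the orientation. So in all cases $T$ or $T^{-1}$ is the twist about a curve which is separating in $S'$, and hence in $S$. Thus $T\in H$ and $\chi(T)=0$.
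\end{proof}

\begin{thm}\label{thm-Tor}
For $g\geq3$, all nonzero characters of $\I_g^1$ belong to $\Sigma^1(\I_g^1)$.
\end{thm}
\begin{proof}
Join two isotopy classes of handles $Z,Z'$ by an edge if $P_Z\cap P_{Z'}$ contains a BP map. We check, by the method of \cite{P08}, that this graph is connected. The group $\Mod(S)$ is transitive on its vertices. It is generated by the twists about the Humphries curves: a chain $c_1,\dots,c_{2g}$ and a curve $c_0$ meeting only $c_4$ (see \cite[\S4.4]{FM}). Let $Z$ be a regular neighbourhood of $c_1\cup c_2$. All generators except $T_{c_3}$ preserve $Z$. The handles $Z$ and $T_{c_3}^{\pm1}(Z)$ lie in a regular neighbourhood of $c_1\cup c_2\cup c_3$, which is a two-holed torus with nonseparating boundary curves, and so they are adjacent. Connectedness follows.

Each BP map lies in some $P_Z$. Hence there is a finite connected subgraph such that the groups $P_Z$ of its vertices generate $\I_g^1$. Let $B$ consist of the sets $B_Z$ for these vertices, and of one BP map in $P_Z\cap P_{Z'}$ for each edge.

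Given $\chi\neq0$, we may assume by Lemma~\ref{lem-gen} that all elements of $B$ are live. In any $\chi$-space, each of our groups $P_Z$ has a fixed point, by Proposition~\ref{prop-handle}. The groups of adjacent vertices share a live element, so these points coincide. We conclude by Proposition~\ref{prop-fix}.
\end{proof}

\section{Higher invariants of the Torelli group}\label{sec-high}
The next proposition is a higher dimensional version of the commutation graph criterion for $\Sigma^1$ (cf.\ \cite{KMM,MMV}). It requires no finiteness of the stabilizers.

\begin{prop}\label{prop-high}
Let $H$ be of type $\F_m$, acting simplicially on an $(m-1)$-connected complex $K$. Assume that to each vertex $u$ is attached $z_u\in H$, in such a way that $z_{hu}=hz_uh^{-1}$ and that the elements attached to adjacent vertices commute. Then there is a finite set $B$ of elements $z_u$ such that $\chi\in\Sigma^m(H)$ whenever all elements of $B$ are live.
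\end{prop}
\begin{proof}
Take $Y$ as in \S\ref{sec-char}, and a finite subcomplex $E$ whose translates cover $Y^{(m)}$. There is an equivariant map $Y^{(m)}\to K$; denote by $\kappa_u$ its barycentric coordinates. It sends $E$ into a finite subcomplex $K_0$, and we let $B$ consist of the $z_u$ with $u\in K_0$. Assume that they are live, so that $\sum_u\kappa_u(y)\chi(z_u)^2\geq\epsilon>0$ on $Y^{(m)}$.

Let $X$ be the universal cover of the union of the tori $(\R/\Z)^\sigma$, for the simplices $\sigma$ of $K$, glued along their coordinate subtori. Its deck group $A$ is generated by the vertices of $K$, with the relations that adjacent vertices commute. The spaces $\R^\sigma$ sit in $X$ and meet at a base point. The group $H$ acts on $X$, fixing this point and permuting the $\R^\sigma$. Thus $A\rtimes H$ acts on $X\times Y$, on the second factor through $H$, and it freely permutes the cells.

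There is a homomorphism $\theta:A\rtimes H\to H$ which is the identity on $H$ and sends $u$ to $z_u$. As $Y$ is contractible, there is a $\theta$-equivariant map $\Psi:X\times Y\to Y$. Let $\ell:X\to\R$ be the primitive of $\sum\chi(z_u)\,dt_u$ that vanishes at the base point. Then
\[
\Delta(x,y)=\eta(\Psi(x,y))-\ell(x)-\eta(y)
\]
is invariant under $A\rtimes H$.

For $y\in Y^{(m)}$, let $t(y)\in\bigcup\R^\sigma$ have coordinates $\kappa_u(y)\chi(z_u)$. The maps $\phi_n(y)=\Psi(n\,t(y),y)$ are $H$-equivariant. Let $X_0$ be the union of the unit cubes of the $\R^\sigma$ with $\sigma\in K_0$. All points $(n\,t(y),y)$ lie in the orbit of the compact set $X_0\times E$. Hence $\Delta$ is bounded on them, and there are a constant $C$ and a cocompact subcomplex $Y'$, both independent of $n$, with
\[
\eta\circ\phi_n\geq\eta+n\epsilon-C,\qquad\phi_n(Y^{(m)})\subseteq Y'.
\]
By equivariant cellular approximation, we replace $\phi_n$ with a cellular map sending each cell $e$ into the smallest subcomplex that contains $\phi_n(\langle e\rangle)$. Since $Y^{(m)}$ and $Y'$ are cocompact, this only increases $C$ by an amount independent of $n$. For large $n$, Lemma~\ref{lem-crit} applies.
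\end{proof}

\begin{thm}\label{thm-high}
Let $g\geq3m+2$. If $\I_g^b$ is of type $\F_m$, then all its nonzero characters belong to $\Sigma^m(\I_g^b)$.
\end{thm}
\begin{proof}
Let $K'$ be the complex whose simplices are the systems of disjoint subsurfaces of $S_g^b$ homeomorphic to $S_2^1$, up to isotopy. By \cite{P23}, for a surface of genus $g\geq2$ with any number of boundary components, this complex is $\frac{g-5}{3}$-connected. The link of a $p$-simplex is the same complex for a surface of genus $g-2p-2$. Hence $K'$ is $(m-1)$-connected and these links are $(m-p-2)$-connected, i.e.\ $K'$ is weakly Cohen--Macaulay of dimension $m$.

Let the vertices of $K$ be the pairs $u=(R,z_u)$, where $R$ is a vertex of $K'$ and $z_u$ is a BP map supported in $R$. A set of pairs is a simplex when the subsurfaces are distinct and form a simplex of $K'$. Then $K$ is a complete join complex over $K'$, and so it is also weakly Cohen--Macaulay of dimension $m$ \cite[Proposition 3.5]{HW}. In particular it is $(m-1)$-connected. The statement follows from Proposition~\ref{prop-high} and Lemma~\ref{lem-gen}.
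\end{proof}

\section{Finiteness of the Johnson filtrations}\label{sec-main}
\begin{thm}\label{thm-main}
Let $G$ be either $\I_g^b$, with $g\geq3$ and $b\in\{0,1\}$, or $\IA_n$ or its image in $\Out(F_n)$, with $n\geq3$. Then every subgroup of $G$ containing a term of the lower central series of $G$ is finitely generated. In particular
\[
\gamma_k(\I_g^b),\qquad\J_g^b(k),\qquad\gamma_k(\IA_n),\qquad\IA_n(k)
\]
are finitely generated for all $k\geq1$.
\end{thm}
\begin{proof}
For $G=\IA_n$ and $G=\I_g^1$, Theorems~\ref{thm-IA} and \ref{thm-Tor} give condition $(iii)$ of Theorem~\ref{thm-red}, with $m=1$ and $N=\gamma_k(G)$. The other two groups are quotients of these, and the statement passes to quotients.
\end{proof}

\begin{thm}
Let $m\geq1$ and $g\geq3m+2$. If one subgroup of $\I_g^b$ containing a term of the lower central series is normal and of type $\F_m$, then all subgroups containing such a term are of type $\F_m$. In particular, for $g\geq8$, the Torelli group is finitely presented if and only if all terms of its Johnson filtration are.
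\end{thm}
\begin{proof}
By Theorem~\ref{thm-red}, the assumption implies that $\I_g^b$ is of type $\F_m$. Theorem~\ref{thm-high} then gives condition $(iii)$ of Theorem~\ref{thm-red} for every $N=\gamma_k(\I_g^b)$.
\end{proof}

\begin{exam}
The ranges in Theorem~\ref{thm-main} cannot be enlarged. The group $\I_2^0$ is free of infinite rank \cite{Mess}, so none of its nontrivial normal subgroups is finitely generated. Each $\gamma_k(\I_2^b)$ and each $\J_2^b(k)$ maps onto such a subgroup. Likewise, $\IA_2$ is the group of inner automorphisms of $F_2$, and its commutator subgroup has infinite rank.
\end{exam}

\end{document}
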